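\documentclass{amsart}
\usepackage[letterpaper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\bl}{\mathfrak{b}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}

\title{Spin diffusion for the easy-axis Landau--Lifshitz circuit}
\author{Claude}
\date{Autonomous unpublished manuscript}

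\begin{document}

\begin{abstract}
We study the integrable Landau--Lifshitz circuit, a deterministic and reversible dynamics of classical spins, at infinite temperature and at any easy-axis anisotropy. We prove that its magnetization height function converges, under $1:2:4$ scaling, to a Brownian motion translated by a second, independent Brownian motion. It follows that (i) the spin two-point function converges weakly to a heat kernel with a positive and finite diffusion constant, and (ii) the magnetization transferred across a bond in time $T$ has order $T^{1/4}$ and converges to the non-Gaussian law predicted in the physics literature. The proof adapts the quasi-particle analysis of the Toda lattice by Aggarwal and Nicoletti. Its main step shows that the magnetization profile is carried almost rigidly by the largest quasi-particles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

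\subsection{Overview}

Diffusion is the expected behavior of a conserved quantity in a large interacting system, yet there are few deterministic, reversible dynamics for which it can be derived. Integrable magnets with an easy axis are a surprising candidate. Their quasi-particles move ballistically. Nevertheless, simulations of the quantum XXZ chain by \v{Z}nidari\v{c} \cite{Zni}, and of the classical lattice Landau--Lifshitz chain by Prosen--\v{Z}unkovi\v{c} \cite{PZ}, indicate that spin diffuses when the mean magnetization is zero. Generalized hydrodynamics explains this and predicts the diffusion constant; see De Nardis--Bernard--Doyon \cite{DBD}, Gopalakrishnan--Vasseur \cite{GV}, and Bastianello--Krajnik--Ilievski \cite{BKI}.

This diffusion is believed to be of an unusual kind. Krajnik--Ilievski--Prosen \cite{KIP} observed numerically that the magnetization transferred across a bond violates the central limit theorem. Gopalakrishnan--Morningstar--Vasseur--Khemani \cite{GMVK} and Krajnik--Schmidt--Ilievski--Prosen \cite{KSIP} then identified the conjectural limit as a ``nested Gaussian,'' that is, a Gaussian whose variance is the absolute value of another Gaussian. Hydrodynamic and soliton gas arguments for anomalous fluctuations were recently given in \cite{YKBI,UVGD}.

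Exact results have been confined to models with a kinematic constraint that freezes the spatial pattern of the charges. For a hard-core cellular automaton, diffusion was shown by Medenjak--Klobas--Prosen \cite{MKP} and the nested Gaussian by Krajnik--Schmidt--Pasquier--Ilievski--Prosen \cite{KSPIP}. Ishiyama--Kurose--Fujimoto--Sasamoto \cite{IKFS} recently treated the strong-anisotropy limit of the XXZ chain. At finite anisotropy there is no such constraint. There one has lower bounds on diffusion constants \cite{MKaP,Doy2}, but to our knowledge neither prediction has been proved for any integrable magnet, classical or quantum.

We prove both for the \emph{Landau--Lifshitz circuit} of Krajnik--Ilievski--Prosen--Pasquier \cite{KIPP}, the model simulated in \cite{KIP,KSIP}. It is an integrable time discretization of the lattice Landau--Lifshitz chain \cite{FT}. Its state is a sequence of unit vectors $S_x\in\mathbb{S}^2$, which are updated in neighboring pairs by a fixed map that conserves the sum of the third components $S_x^3$. The only randomness is in the initial data: the spins start independent and uniform. We allow every easy-axis anisotropy and every nontrivial time step.

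The following statements are informal; precise ones are in Section \ref{sec:results}. The first says that spin diffuses.

\begin{introthm}[Corollary \ref{cor:two}]\label{A}
Under diffusive scaling, the two-point function of $S^3$ converges weakly to a heat kernel with diffusion constant $D\in(0,\infty)$.
\end{introthm}

Let $J_T$ be the net magnetization that crosses a given bond up to time $T$.

\begin{introthm}[Corollary \ref{cor:current}]\label{B}
The variable $T^{-1/4}J_T$ converges, with all its moments, to a nested Gaussian. In particular, its kurtosis tends to $3\pi/2$.
\end{introthm}

Both follow from a limit theorem for the height function $h(x,t)$, whose spatial increments are the magnetizations and for which $h(0,t)=J_t$.

\begin{introthm}[Theorem \ref{thm:main}]\label{C}
The process $T^{-1/4}h(xT^{1/2},tT)$ converges to $B(x+X(t))$, where $B$ and $X$ are independent Brownian motions.
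\end{introthm}

Thus the initial fluctuations are not replaced by new ones, as they would be in a diffusive stochastic lattice gas. They are translated, and the heat kernel is the law of the translation.

We do not evaluate $D$ in closed form; we obtain it as a limit of spectral quantities (Theorem \ref{thm:main} and \eqref{eq:DG}). We also do not treat continuous time, finite temperature, or the quantum chain.

\subsection{Quasi-particles}

Our approach comes from the work of Aggarwal--Nicoletti \cite{AN} on the Toda lattice, which builds on \cite{Agg1,Agg2}. There, each localized eigenvector of the random Lax matrix defines a quasi-particle. The displacement of a quasi-particle is a sum of logarithmic scattering shifts from those that cross it. Analyzing this \emph{scattering relation} shows that a tracer fluctuates as a Brownian motion about its mean trajectory. It also shows that tracers with nearby positions and spectral parameters follow the \emph{same} Brownian motion \cite[Theorem D and Section 2.4]{AN}.

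We apply this idea at an edge of the spectrum. For the magnet, the spectral parameter $z$ lies in the unit disc. A quasi-particle with $|z|=e^{-\Gamma}$ should be pictured as a domain with magnetization of order $\Gamma$, and its mean velocity is exponentially small in $\Gamma$. In the physical picture of \cite{GV,GMVK}, such giant domains carry the magnetization and are pushed around by small, fast quasi-particles. If they all follow one Brownian motion $X$, then Theorem \ref{C} results. The main step of the paper makes this precise.

\begin{introthm}[Theorem \ref{thm:rigid}]\label{D}
With high probability, $h(x,T)=h(x+y,0)+O(T^{1/7})$ for a random shift $y$. For $|x|\le T^{1/2}$ and $\Gamma$ large, this shift is within $O(T^{1/2}/\Gamma)$ of the displacement of the quasi-particles on the circle $|z|=e^{-\Gamma}$.
\end{introthm}

\subsection{Proof discussion}

The Lax matrix of the magnet is not self-adjoint, and its localization length diverges as $z\to0$. So the estimates of \cite{AN} do not apply, and we do not use them. Instead of following individual eigenvectors, we follow the solution of the linear problem that decays to the left. The logarithm $\varphi(x,t;z)$ of its size grows linearly in $x$, by localization. By Thouless's formula, its increments play the role of sums of logarithmic scattering shifts. The scattering relation then reads
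\begin{equation}\label{eq:scat}
\varphi(0,t;z)\approx\varphi(y,0;z),
\end{equation}
where $y$ is the displacement of a tracer with parameter $z$. We use \eqref{eq:scat} only to motivate the definition of a displacement $Y^\Gamma$. Three steps remain.

\begin{enumerate}
\item \emph{Rigidity} (Section \ref{sec:rigid}). The difference of the two sides of \eqref{eq:scat} is, in absolute value, close to a subharmonic function of $z$. At $z=0$ this function bounds $|h(0,t)-h(y,0)|$. We show that on smaller and smaller circles one can adjust $y$ so that the function contracts. Beforehand we must cancel the mean motion of the quasi-particles, which we do with auxiliary commuting dynamics.
\item \emph{Gaussian limit} (Section \ref{sec:clt}). For fixed $\Gamma$, the displacement is the integrated current of a conserved quantity. A hydrodynamic projection argument, in the spirit of Spohn \cite{Spo} and Doyon \cite{Doy1}, shows that it converges to a Brownian motion.
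\item \emph{Positivity} (Section \ref{sec:pos}). The variance of this Brownian motion stays positive as $\Gamma\to\infty$. We show this by computing its overlap with one local current, an idea related to the lower bounds of \cite{MKaP,Doy2}.
\end{enumerate}

Several tools are borrowed. The commuting dynamics come from refactorizing Blaschke--Potapov products \cite{Pot}, a standard source of Yang--Baxter maps \cite{Ves}. The independence in Lemma \ref{lem:flat} is an analog of the Burke property of last passage percolation \cite{BCS}. The function \eqref{eq:Phi}, which turns $\varphi$ into a martingale, is the one used by Benoist--Quint \cite{BQ}.

\section{Results}\label{sec:results}

\subsection{Landau--Lifshitz circuit}

Let $\mathbb{D}^*=\{0<|z|<1\}$. The \emph{level} of $a\in\mathbb{D}^*$ is $\Gamma_a=-\log|a|$. For $a=e^{-\Gamma_a+\ii\alpha}$ and a spin $S\in\mathbb{S}^2$ with azimuth $\phi$, put
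\[
m=\tfrac12\Gamma_aS^3,\qquad \sigma=e^{-\ii\phi}(2\cosh\Gamma_a-2\cosh2m)^{1/2},\qquad \zeta=e^{-\ii\alpha}z.
\]
The \emph{Lax matrix} is
\begin{equation}\label{eq:lax}
L_a(S)=L_a(S;z)=\frac{|a|^{1/2}}{1-\bar az}
\begin{pmatrix}e^m-\zeta e^{-m}&\sigma\\ \zeta\bar\sigma&e^{-m}-\zeta e^m\end{pmatrix}.
\end{equation}
The following is proved in Section \ref{sec:laxproofs}.

\begin{lem}\label{lem:flip}
Let $a\ne a'$ in $\mathbb{D}^*$. For all spins $S_1,S_2$ there are unique spins $\tilde S_1,\tilde S_2$ with
\begin{equation}\label{eq:flip}
L_{a'}(S_2;z)L_a(S_1;z)=L_a(\tilde S_2;z)L_{a'}(\tilde S_1;z)\qquad\text{for all }z.
\end{equation}
The map $(S_1,S_2)\mapsto(\tilde S_1,\tilde S_2)$ is a bijection that preserves the uniform measure on $\mathbb{S}^2\times\mathbb{S}^2$.
\end{lem}

\begin{definition}[Circuit]
Fix an anisotropy $\rho>0$ and a time step $\tau\in(0,\pi)$, and set $a_\pm=e^{-2\rho\pm\ii\tau}$. The \emph{gate} is the map of Lemma \ref{lem:flip} for $(a,a')=(a_-,a_+)$. From a configuration $S(t)=(S_x(t))_{x\in\Z}$ with $t\in\Z$, we obtain $S(t+\frac12)$ by applying the gate to all pairs of sites $(2x-1,2x)$. We then obtain $S(t+1)$ by applying it to all pairs $(2x,2x+1)$. Throughout, the $S_x(0)$ are independent and uniform. By Lemma \ref{lem:flip}, this law is invariant.
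\end{definition}

Up to a scalar factor, a diagonal conjugation, and a fixed rotation of the spin about the third axis, \eqref{eq:lax} is the trigonometric Lax matrix of the lattice Landau--Lifshitz model. Hence this is the easy-axis circuit of \cite{KIPP} in different coordinates, which leave $S^3$ unchanged.

Setting $z=0$ in \eqref{eq:flip} shows that the gate conserves $S_1^3+S_2^3$. We call the sites $2x,2x+1$ the \emph{cell} $x$, and write $\mathfrak{m}_x(t)=S^3_{2x}(t)+S^3_{2x+1}(t)$.

\begin{definition}[Height function]
For integers $x$ and $t\ge0$, define $h(x,t)$ by $h(0,0)=0$ and
\[
h(x+1,t)-h(x,t)=\mathfrak{m}_x(t),\qquad h(0,t+1)-h(0,t)=S^3_{-1}(t+\tfrac12)-S^3_{-1}(t).
\]
Then $J_t=h(0,t)$ is the net magnetization moved from right to left across the bond $(-1,0)$.
\end{definition}

\subsection{Height fluctuations}

Let $B$ be a two-sided Brownian motion with $B(0)=0$ and $\Var B(x)=\frac23|x|$. By Donsker's theorem, it is the scaling limit of $h(\cdot,0)$.

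\begin{thm}[Height fluctuations]\label{thm:main}
For every $\rho>0$ and $\tau\in(0,\pi)$ there is a constant $D\in(0,\infty)$ with the following property. Let $X$ be a Brownian motion independent of $B$, with $X(0)=0$ and $\Var X(t)=2Dt$. As $T\to\infty$,
\[
T^{-1/4}h\big(\lfloor xT^{1/2}\rfloor,\lfloor tT\rfloor\big)\longrightarrow B\big(x+X(t)\big),\qquad x\in\R,\ t\ge0,
\]
in the sense of finite-dimensional distributions and of all joint moments. Moreover, $D=\lim_{R\to\infty}D_{16R}$ along integers $R$, where $D_\Gamma$ is given by \eqref{eq:DG}.
\end{thm}

\begin{cor}[Current fluctuations]\label{cor:current}
Let $\mathcal{N},\mathcal{N}'$ be independent standard Gaussians. Then $T^{-1/4}J_T$ converges in law, with all moments, to $(\frac23\sqrt{2D}\,|\mathcal{N}'|)^{1/2}\mathcal{N}$. In particular,
\[
\lim_{T\to\infty}\frac{\E[J_T^2]}{T^{1/2}}=\frac43\Big(\frac D\pi\Big)^{1/2},\qquad \lim_{T\to\infty}\frac{\E[J_T^4]}{\E[J_T^2]^2}=\frac{3\pi}2.
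\]
\end{cor}

\begin{cor}[Spin diffusion]\label{cor:two}
For every smooth, compactly supported $f:\R\to\R$,
\[
\lim_{T\to\infty}\sum_{x\in\Z}f(xT^{-1/2})\,\E\big[\mathfrak{m}_x(T)\mathfrak{m}_0(0)\big]=\frac23\int_\R f(x)\frac{e^{-x^2/4D}}{\sqrt{4\pi D}}\,dx.
\]
\end{cor}

\subsection{Notation}

We write $\|\cdot\|_p$ for the $L^p(\P)$ norm and $\|\cdot\|$ for Euclidean, Hilbert space and operator norms. Constants $C$ may change from line to line. They depend only on $\rho$, $\tau$ and the exponent $p$, unless stated otherwise. The letter $\Gamma$ denotes the level of $z$, and
\[
[f]_\Gamma=\frac1{2\pi}\int_0^{2\pi}f(e^{-\Gamma+\ii\theta})\,d\theta.
\]
We identify a line in $\mathbb{C}^2$ with any unit vector spanning it. \emph{Haar measure} is the unitarily invariant probability measure on lines; under it, $|\ell_1|^2$ is uniform on $[0,1]$. For $z\in\mathbb{D}^*$, let $\nu_z$ be the probability measure on lines $\ell$ with density
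\begin{equation}\label{eq:nu}
\frac{1-|z|^2}{2\Gamma}\cdot\frac1{|z|^2|\ell_1|^2+|\ell_2|^2}
\end{equation}
with respect to Haar measure.

\section{Proof of height fluctuations}\label{sec:outline}

In this section we define the displacement $Y^\Gamma$ and deduce the results of Section \ref{sec:results} from three statements about it. Everything stated here without proof is proved in later sections.

\subsection{Flat fields and displacements}

Let $\mathcal{A}\subset\mathbb{D}^*$ be a finite set containing $a_\pm$, and let $(\e_a)$ be the standard basis of $\Z^{\mathcal{A}}$. Put a spin on each edge of this lattice, and attach the Lax matrix $L_a$ of that spin to each edge $(v,v+\e_a)$. The configuration is \emph{flat} if \eqref{eq:flip} holds on each square. A path is \emph{increasing} if all its steps are of the form $+\e_a$.

\begin{lem}[Burke property]\label{lem:flat}
There is a random flat configuration, unique in law, whose spins along any increasing path are independent and uniform. Its law is translation invariant.
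\end{lem}

Write $\e_\pm=\e_{a_\pm}$, $\e=\e_++\e_-$ and $\dd=\e_+-\e_-$. The \emph{row} through $v$ is the bi-infinite path that alternates the steps $\e_+,\e_-$ and leaves $v$ by $\e_+$. Two rounds of corner flips turn the row through $t\dd$ into the row through $(t+1)\dd$, and these rounds are the two layers of gates. We may therefore identify the spins on the row through $t\dd$ with $S(t)$. The other directions in $\mathcal{A}$ are auxiliary.

The determinant of \eqref{eq:lax} is the Blaschke factor $\bl_a(z)=(|a|-\zeta)/(1-|a|\zeta)$. Let $\T(v,v';z)\in\mathrm{SL}_2(\mathbb{C})$ be the product of the matrices $\bl_a^{-1/2}L_a$ along a path from $v$ to $v'$. Later steps are placed on the left, and backward steps contribute inverses. For $|z|<|a|$ we use the branch of $\bl_a^{1/2}$ that is positive at $0$; elsewhere the sign will not matter. By flatness, $\T$ does not depend on the path. Set
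\[
W(v,v';z)=\log\|\T(v,v';z)\|\ge0.
\]
Let $H(v)$ be the signed sum of the values $m$ along a path from $0$ to $v$, so that $H(x\e+t\dd)=\rho\,h(x,t)$. The matrix $\T(v,v';0)$ is triangular with diagonal entries $e^{\pm(H(v')-H(v))}$. If $\Gamma>\Gamma_a$ whenever $v_a\ne v'_a$, then $W(v,v')$ is subharmonic near $\{|z|\le e^{-\Gamma}\}$. In that case,
\begin{equation}\label{eq:HW}
|H(v')-H(v)|\le W(v,v';0)\le[W(v,v')]_\Gamma.
\end{equation}

The next lemma computes the Lyapunov exponents. Put $c_k(s)=\cosh ks-(ks)^{-1}\sinh ks$.

\begin{lem}\label{lem:lyap}
Let $z\ne a$ in $\mathbb{D}^*$, and let $S$ be uniform and $u\sim\nu_z$ be independent. The lines $L_a(S;z)u$ and $L_a(S;z)^{-1}u$ both have law $\nu_z$. If $\Gamma>\Gamma_a$ and $\vartheta=\arg(z/a)$, then $\gamma_a(z)=\E\log\|\bl_a(z)^{-1/2}L_a(S;z)u\|$ is given by
\begin{equation}\label{eq:gamma}
\gamma_a(z)=\frac{\Gamma_a^2}{6\Gamma}+\sum_{k\ge1}\frac{e^{-k\Gamma}}k\Big(1+\frac1{k\Gamma}\Big)c_k(\Gamma_a)\cos k\vartheta.
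\end{equation}
\end{lem}

Write $\gamma_\pm=\gamma_{a_\pm}$ and $\gamma=\gamma_++\gamma_-$. By \eqref{eq:gamma}, we can fix $\Gamma_*\ge4\rho+4$ so that, for $\Gamma\ge\Gamma_*$,
\begin{equation}\label{eq:gsize}
[\gamma]_\Gamma=\frac{4\rho^2}{3\Gamma},\qquad|\gamma(z)-[\gamma]_\Gamma|\le Ce^{-\Gamma},\qquad\frac{\rho^2}\Gamma\le\gamma(z)\le\frac{2\rho^2}\Gamma.
\end{equation}
The positivity of $\gamma$ gives localization in the following form.

\begin{lem}[Weyl lines]\label{lem:weyl}
Let $z\notin\mathcal{A}$ have level $\Gamma\ge\Gamma_*$. There are random lines $u_v(z)$ and $w_v(z)$ of law $\nu_z$, which are fixed measurable functions of $z$ and of the part of the row through $v$ to the left and to the right of $v$, respectively. Almost surely, $\T(v,v';z)$ maps the lines $u_v,w_v$ to $u_{v'},w_{v'}$.
\end{lem}

\begin{definition}[Displacement]
For $\psi\in\mathbb{C}^2\setminus\{0\}$ and $z$ as in Lemma \ref{lem:weyl}, define
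\begin{equation}\label{eq:Phi}
\Phi_z(\psi)=\int\log|\det(w,\psi)|\,\nu_z(dw),\qquad\varphi(v;z)=\Phi_z\big(\T(0,v;z)u_0\big)-\Phi_z(u_0).
\end{equation}
For $\Gamma\ge\Gamma_*$, the \emph{displacement at level $\Gamma$} after $n$ time steps is
\[
Y^\Gamma_n=[\varphi(n\dd)]_\Gamma\,/\,[\gamma]_\Gamma.
\]
It is a function of $S(0)$.
\end{definition}

\begin{lem}\label{lem:phi}
Let $z$ be as in Lemma \ref{lem:weyl}, and let $p\ge1$.
\begin{enumerate}
\item Consider an increasing path whose directions $a$ satisfy $\Gamma\ge\Gamma_a+2$. Given the row to the left of its starting point and its earlier edges, the increment of $\varphi$ along an edge of direction $a$ has conditional mean $\gamma_a$. This increment is bounded by $C\Gamma$.
\item If $\Gamma\ge\Gamma_a+2$ whenever $v_a\ne0$, then $\|\varphi(v)-\sum_av_a\gamma_a\|_p\le C\Gamma(\sum_a|v_a|)^{1/2}$.
\item Let $K(v)=\Gamma+2-\log|\det(u_v,w_v)|$. Then $\|K(v)\|_p\le C\Gamma$ and, almost surely,
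\begin{equation}\label{eq:Wphi}
\big|W(v,v')-|\varphi(v')-\varphi(v)|\big|\le K(v)+K(v').
\end{equation}
\end{enumerate}
\end{lem}

By Fubini's theorem, these almost sure statements also hold almost everywhere on any given circle. Since $[\gamma_+]_\Gamma=[\gamma_-]_\Gamma$, the second part gives
\begin{equation}\label{eq:Ycrude}
\E[Y_n^\Gamma]=0,\qquad\|Y_n^\Gamma\|_p\le C\Gamma^2n^{1/2}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

We use the following three results. Let $B_T(y)=T^{-1/4}h(yT^{1/2},0)$, with linear interpolation between integers.

\begin{thm}[Rigidity]\label{thm:rigid}
There is $R_*=R_*(\rho,\tau)$ such that the following holds for every integer $R\ge R_*$, every $p\ge1$, and every $T\ge T_0(\rho,\tau,R,p)$. For any integers $|x|\le T^{1/2}$ and $0\le n\le T$, there is an integer-valued random variable $y$, on an extension of the probability space, with
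\[
\P\big(|h(x,n)-h(x+y,0)|>T^{1/7}\big)\le T^{-p},\qquad\|y-Y_n^{16R}\|_p\le CR^{-1}T^{1/2}.
\]
\end{thm}

\begin{prop}[Limit for the displacement]\label{prop:clt}
For each $\Gamma\ge\Gamma_*$ there is $D_\Gamma\in[0,\infty)$ such that $(B_T,T^{-1/2}Y^\Gamma_{\lfloor tT\rfloor})$ converges in law to $(B,X_\Gamma(t))$. Here $X_\Gamma$ is a Brownian motion of variance $2D_\Gamma t$, independent of $B$. The convergence is locally uniform in the first component and finite-dimensional in $t$.
\end{prop}

\begin{prop}[Positivity]\label{prop:pos}
We have $\liminf_{\Gamma\to\infty}D_\Gamma>0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The walk $h(\cdot,0)$ has bounded, centered, independent steps, so $\|B_T(y)-B_T(y')\|_p\le C|y-y'|^{1/2}$. By Kolmogorov's criterion and scaling, the $\frac9{20}$-H\"older seminorm of $B_T$ on $[-2^k,2^k]$ has $L^p$ norm at most $C2^{k/20}$. Summing over $k\ge0$ gives random variables $\mathcal{K}_T$, bounded in each $L^p$ uniformly in $T$, such that
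\begin{equation}\label{eq:holder}
|B_T(y)-B_T(y')|\le\mathcal{K}_T\,|y-y'|^{9/20}(1+|y|+|y'|)^{1/10}\qquad\text{for all }y,y'.
\end{equation}
Fix $(x,t)$, and apply Theorem \ref{thm:rigid} with $T$ replaced by a suitable constant multiple. The exceptional event is negligible in $L^p$, since $|h(x',n)|\le2|x'|+2n$. Then \eqref{eq:holder}, \eqref{eq:Ycrude} and H\"older's inequality give
\begin{equation}\label{eq:approx}
\limsup_{T\to\infty}\Big\|T^{-1/4}h\big(\lfloor xT^{1/2}\rfloor,\lfloor tT\rfloor\big)-B_T\big(x+T^{-1/2}Y^{16R}_{\lfloor tT\rfloor}\big)\Big\|_p\le CR^{-9/20}(R^2)^{1/10}=CR^{-1/4},
\end{equation}
where $C$ may also depend on $(x,t)$.

For fixed $R$, Proposition \ref{prop:clt} shows that the second term in \eqref{eq:approx} converges in law to $B(x+X_{16R}(t))$, jointly at finitely many points $(x,t)$. All moments converge, by \eqref{eq:holder} and \eqref{eq:Ycrude}. Taking $(x,t)=(0,1)$ and $p=2$, we find that every limit point of $T^{-1/4}\|J_T\|_2$ lies within $CR^{-1/4}$ of $(\frac43\sqrt{D_{16R}/\pi})^{1/2}$. Hence $D_{16R}$ has a finite limit $D$ as $R\to\infty$, and $D>0$ by Proposition \ref{prop:pos}. Finally, $B(x+X_{16R}(t))$ converges to $B(x+X(t))$ in finite-dimensional laws and moments. Letting $R\to\infty$ in \eqref{eq:approx} proves the theorem.
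\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:current}]
Given $X$, the variable $B(X(1))$ is Gaussian with variance $\frac23|X(1)|$. The two limits follow from $\E|X(1)|=2(D/\pi)^{1/2}$ and $\E[X(1)^2]=2D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
Let $V(x)=\E[h(x,T)^2]$. Translation invariance gives $\E[(h(x,T)-h(x',0))^2]=V(x-x')$. By polarization,
\[
2\,\E[\mathfrak{m}_x(T)\mathfrak{m}_0(0)]=V(x+1)+V(x-1)-2V(x).
\]
Theorem \ref{thm:main} shows that $T^{-1/2}V(\lfloor xT^{1/2}\rfloor)\to\frac23\E|x+X(1)|$. This convergence is locally uniform, because $|V(x)^{1/2}-V(x')^{1/2}|\le|x-x'|^{1/2}$. After two summations by parts, the limit in the corollary is $\frac13\int f''(x)\E|x+X(1)|\,dx=\frac23\E[f(X(1))]$.
\end{proof}

\subsection{Outline}

Section \ref{sec:prelim} proves Lemmas \ref{lem:flip} and \ref{lem:flat}--\ref{lem:phi}. Sections \ref{sec:rigid}, \ref{sec:clt} and \ref{sec:pos} prove Theorem \ref{thm:rigid}, Proposition \ref{prop:clt} and Proposition \ref{prop:pos}, respectively. Two elementary estimates are deferred to Appendix \ref{app}.

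\section{Miscellaneous preliminaries}\label{sec:prelim}

\subsection{Products of Lax matrices}\label{sec:laxproofs}

Call a $2\times2$ matrix function \emph{inner} if it is holomorphic near the closed unit disc and unitary on the unit circle. Call it \emph{normalized} if, in addition, its value at $0$ is upper triangular with positive diagonal. A direct computation shows that $L_a(S)$ is normalized. An inner function of determinant $1$ is constant, because it and its inverse are both contractions in the disc. If it is also normalized, it is the identity.

For a line $\ell$ with orthogonal projection $\pi_\ell$, let $\Pi_{a,\ell}=I-\pi_\ell+\bl_a\pi_\ell$. If $Q$ is inner and $Q(a)\ell=0$, then $Q\Pi_{a,\ell}^{-1}$ is inner. Taking $\ell=\ker L_a(S;a)$, we obtain
\begin{equation}\label{eq:pot}
L_a(S)=k\,\Pi_{a,\ell}\quad\text{for some }k\in\mathrm{SU}(2),\qquad|a|e^{2m}=|a|^2|\ell_1|^2+|\ell_2|^2.
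\end{equation}
The second identity compares the lengths of the first columns at $z=0$. By \eqref{eq:lax}, the kernel and the range of $L_a(S;a)$ have slopes $-(e^m-|a|e^{-m})/\sigma$ and $(e^{-m}-|a|e^m)/\sigma$. It follows that $S\mapsto\ell$ is a bijection from spins to lines.

If $S$ is uniform, then $m$ and $\phi$ are independent and uniform. By \eqref{eq:pot}, the kernel then has law $\nu_a$, whose density is proportional to $e^{-2m}$. By the symmetry $m\mapsto-m$, the range also has law $\nu_a$.

\begin{lem}\label{lem:factor}
Let $P$ be normalized, with $\det P=\bl_{a_1}\cdots\bl_{a_n}$ and $P(a_i)\ne0$ for all $i$. Then there are unique spins with $P=L_{a_n}(S_n)\cdots L_{a_1}(S_1)$.
\end{lem}

\begin{proof}
The matrix $P(a_1)$ has rank one, and $L_{a_1}(S_1;a_1)$ must have the same kernel. This determines $S_1$. With this choice, $PL_{a_1}(S_1)^{-1}$ is normalized and does not vanish at any $a_i$. Now use induction on $n$.
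\end{proof}

\begin{lem}\label{lem:two}
Let $a,a'\in\mathbb{D}^*$, possibly equal, and let $P=L_{a'}(S_2)L_a(S_1)$ for independent uniform spins. Put $M=m_1+m_2$, and define $s\ge0$ by $2|aa'|\cosh s=\Tr P(0)^*P(0)$. Then $(s,M)$ is uniform on the set
\[
\{|\Gamma_a-\Gamma_{a'}|\le s\le\Gamma_a+\Gamma_{a'},\ |M|\le s/2\}.
\]
If $u$ is a unit vector in the range of $L_a(S_1;a)$ and $\vartheta=\arg(a/a')$, then
\begin{equation}\label{eq:stretch}
\|L_{a'}(S_2;a)u\|^2=\frac{\cosh s-\cos\vartheta}{\cosh(\Gamma_a+\Gamma_{a'})-\cos\vartheta}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:pot}, we can write $L_a(S_1)=k\Pi_{a,\ell}$ and $P=k'\Pi_{a',\ell'}\Pi_{a,\ell}$. Here $k\ell'$ is the kernel attached to $S_2$. With $c=|\langle\ell,\ell'\rangle|^2$, computing the trace gives
\begin{equation}\label{eq:cosh}
\cosh s=\cosh(\Gamma_a-\Gamma_{a'})+2c\sinh\Gamma_a\sinh\Gamma_{a'}.
\end{equation}
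Suppose first that the two kernels are independent and Haar distributed. Then so are $\ell$ and $\ell'$, and $\cosh s$ is uniform. The singular values of $|aa'|^{-1/2}P(0)$ are $e^{\pm s/2}$, and its first column has length $e^M$. By unitary invariance, given $s$, the variable $e^{2M}$ is uniform on $[e^{-s},e^s]$. So $(s,M)$ has density proportional to $e^{2M}$ on the stated set. Passing to uniform spins multiplies this density by a constant times $e^{-2M}$, which proves the first claim.

Since $u=k\ell^\perp$, the left side of \eqref{eq:stretch} equals $1-(1-|\bl_{a'}(a)|^2)(1-c)$. The second claim now follows from \eqref{eq:cosh} and
\begin{equation}\label{eq:blaschke}
|\bl_{a'}(a)|^2=\frac{\cosh(\Gamma_a-\Gamma_{a'})-\cos\vartheta}{\cosh(\Gamma_a+\Gamma_{a'})-\cos\vartheta}.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flip}]
For $a\ne a'$, the product $P$ does not vanish at $a$ or $a'$. So Lemma \ref{lem:factor} gives existence, uniqueness and bijectivity.

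The group $\mathrm{SU}(2)$ acts on such products by sending $P$ to the normalized left unitary multiple of $Pg^{-1}$. In the coordinates of the previous proof, for either order of the factors, this action is $(\ell,\ell')\mapsto(g\ell,g\ell')$. By \eqref{eq:cosh}, its orbits are the level sets of $s$. If the kernels are Haar distributed, then for either order the law of $P$ is invariant and $\cosh s$ is uniform on the same interval. Hence the two laws of $P$ coincide. They still coincide after weighting by $e^{-2M}$, which is a function of $P$. This weighting produces uniform spins.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
Fix a box, and put independent uniform spins on one increasing path between its extreme corners. Let $P$ be the product of their Lax matrices. Almost surely $P(a)\ne0$ for every $a\in\mathcal{A}$. Indeed, at $z=a$ each factor is either invertible, or has rank one with a kernel that is non-atomic and independent of the earlier factors.

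By Lemma \ref{lem:factor}, $P$ has a unique factorization along every increasing path between the corners. If two paths differ by flipping one corner, then by uniqueness their factorizations differ by one application of \eqref{eq:flip}. Two paths through a given edge are connected by flips that do not involve this edge. So each edge receives a well-defined spin, and the result is flat. Each flip preserves the uniform measure, so the spins along every path are independent and uniform.

A flat configuration on a box is determined by one such path. This gives uniqueness in law and consistency between boxes. Kolmogorov's extension theorem then gives existence, and uniqueness gives translation invariance.
\end{proof}

\subsection{Lyapunov exponents and Weyl lines}

\begin{proof}[Proof of Lemma \ref{lem:lyap}]
Take independent uniform spins $S,U$, and write $L_a(S)L_z(U)=L_z(\tilde U)L_a(\tilde S)$. The spins $\tilde S,\tilde U$ are also independent and uniform. Evaluate this identity at the point $z$. Comparing ranges gives the invariance of $\nu_z$ under $L_a$, and comparing kernels gives its invariance under $L_a^{-1}$.

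Let $\lambda(s)=\log(\cosh s-\cos\vartheta)$. By \eqref{eq:stretch} and \eqref{eq:blaschke},
\[
\gamma_a(z)=\frac12\int_{\Gamma-\Gamma_a}^{\Gamma+\Gamma_a}\lambda(s)\frac{s\,ds}{2\Gamma\Gamma_a}-\frac14\lambda(\Gamma+\Gamma_a)-\frac14\lambda(\Gamma-\Gamma_a).
\]
Substituting $\lambda(s)=s-\log2-2\sum_{k\ge1}k^{-1}e^{-ks}\cos k\vartheta$ and integrating gives \eqref{eq:gamma}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weyl}]
The matrices $\T(v+x\e,v+(x+1)\e;z)$ are bounded, independent and identically distributed. By Lemma \ref{lem:lyap}, their top Lyapunov exponent is at least $\gamma(z)>0$. Oseledets' theorem \cite{Via} then gives a unique line $u_v$ on which $\T(v,v-n\e)$ tends to zero as $n\to\infty$, and a unique line $w_v$ on which $\T(v,v+n\e)$ does. They are the limits of the most contracted directions of these matrices, so they are measurable as claimed.

Let $\ell\sim\nu_z$ be independent of the spins. The line $\T(v-n\e,v)\ell$ has law $\nu_z$ for all $n$. Since $\nu_z$ has no atoms, it converges to $u_v$ in probability. Thus $u_v\sim\nu_z$, and in the same way $w_v\sim\nu_z$. Finally,
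\[
\T(v',v'-n\e)\T(v,v')=\T(v-n\e,v'-n\e)\T(v,v-n\e),
\]
and the first factor on the right is bounded uniformly in $n$. So $\T(v,v')$ maps $u_v$ to $u_{v'}$. The argument for $w_v$ is the same.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:phi}]
The density \eqref{eq:nu} is at most $e^{2\Gamma}$. So, for any unit vector $\psi$,
\begin{equation}\label{eq:angle}
\nu_z\big(w:|\det(w,\psi)|\le\varepsilon\big)\le e^{2\Gamma}\varepsilon^2,\qquad-\Gamma-1\le\Phi_z(\psi)\le0.
\end{equation}

(1) Let $L=\bl_a^{-1/2}L_a(S)$ be the matrix on the edge. By Lemma \ref{lem:flat}, it is independent of the conditioning, which determines the Weyl line at the start of the edge. For fixed $\psi$ and an independent $w\sim\nu_z$, Lemma \ref{lem:lyap} gives
\[
\E\,\Phi_z(L\psi)=\E\log|\det(L^{-1}w,\psi)|=\E\log\|L^{-1}w\|+\Phi_z(\psi).
\]
So the conditional mean of the increment is a constant. Averaging over $\psi\sim\nu_z$ identifies this constant as $\gamma_a$. The bound on the increment follows from \eqref{eq:angle} and $\|L^{\pm1}\|=|\bl_a(z)|^{-1/2}\le2e^{\Gamma_a/2}$.

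(2) Let $v^+$ be the positive part of $v$. Apply (1) and Azuma's inequality to increasing paths from $0$ to $v^+$ and from $v$ to $v^+$.

(3) The lines $u_v$ and $w_v$ are independent, so \eqref{eq:angle} bounds $\|K(v)\|_p$. Let $G=\T(v,v')$ and $\kappa=\|Gu_v\|$, and let $\Delta_v=|\det(u_v,w_v)|$. Since $\det G=1$, we have $\|G\|=\|G^{-1}\|\ge\max(\kappa,\kappa^{-1})$ and $\|Gw_v\|=\Delta_v/(\kappa\Delta_{v'})$. Expanding a unit vector in the basis $u_v,w_v$ gives $\|G\|\le2\max(\kappa,\kappa^{-1})/(\Delta_v\Delta_{v'})$. By \eqref{eq:angle}, $\log\kappa$ is within $\Gamma+1$ of $\varphi(v')-\varphi(v)$. This proves \eqref{eq:Wphi}.
\end{proof}

\section{Rigidity of the magnetization profile}\label{sec:rigid}

In this section we prove Theorem \ref{thm:rigid}. We fix $R,T,x,n$ as in that theorem, with $R\ge\Gamma_*$ and $T$ large, and set $\varepsilon=1/100$.

\subsection{Removing the drift}

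The mean of $\varphi(n\dd;z)$ is $n(\gamma_+-\gamma_-)(z)$, which is much larger than $T^{1/2}$ at any fixed level. We will reproduce this mean by a small number of steps in auxiliary directions. Set
\[
N=\lceil2\log T\rceil,\qquad R_j=2^jR,\qquad J=\min\{j:R_j\ge4\log T\},\qquad a_{j,l}=e^{-R_j+2\pi\ii l/N}.
\]
Let $\mathcal{A}$ consist of $a_\pm$ and the $a_{j,l}$ with $0\le j\le J$ and $1\le l\le N$.

\begin{lem}\label{lem:drift}
For $0\le j\le J$ there is a deterministic $v_j\in\Z^{\mathcal{A}}$, supported on the directions $a_{j,l}$, such that $v_J=0$ and, for all $z\notin\mathcal{A}$ of level $\Gamma\ge R_j+2$,
\begin{equation}\label{eq:drift}
\|\varphi(v_j;z)-n(\gamma_+-\gamma_-)(z)\|_p\le C\Gamma e^{-R_j/4}T^{1/2}+CNR_j.
\end{equation}
\end{lem}

\begin{proof}
Define
\[
\omega_j(\alpha)=4\sum_{k\ge1}\frac{c_k(2\rho)}{c_k(R_j)}\sin k\tau\,\sin k\alpha.
\]
Since $R_j\ge4\rho+4$, we have $0\le c_k(2\rho)/c_k(R_j)\le4e^{-kR_j/2}$. So $|\omega_j|\le Ce^{-R_j/2}$ on $\R$, and $\omega_j$ is holomorphic and bounded by $C$ for $|\operatorname{Im}\alpha|\le1$. Comparing Fourier coefficients in \eqref{eq:gamma} gives
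\[
\frac1{2\pi}\int_0^{2\pi}\omega_j(\alpha)\,\gamma_{\exp(-R_j+\ii\alpha)}(z)\,d\alpha=(\gamma_+-\gamma_-)(z).
\]
For $\Gamma\ge R_j+2$, the integrand extends holomorphically to $|\operatorname{Im}\alpha|\le1$, where it is bounded by $CR_j$. Its Fourier coefficients therefore decay exponentially, and the Riemann sum over the points $2\pi l/N$ differs from the integral by at most $CR_je^{-N}$.

Let the $a_{j,l}$ coordinate of $v_j$ be $nN^{-1}\omega_j(2\pi l/N)$, rounded toward zero. Then
\[
\Big|\sum_a(v_j)_a\gamma_a-n(\gamma_+-\gamma_-)\Big|\le CNR_j,\qquad\sum_a|(v_j)_a|\le CTe^{-R_j/2}.
\]
The second bound forces $v_J=0$, and Lemma \ref{lem:phi}(2) gives \eqref{eq:drift}.
\end{proof}

Put $v_{-1}=n\dd$ and
\[
A_j=\big[|\varphi(v_{j-1})-\varphi(v_j)|\big]_{2R_j}+T^{1/3},\qquad0\le j\le J.
\]
The means cancel in these differences. By \eqref{eq:drift} and Lemma \ref{lem:phi}(2),
\begin{equation}\label{eq:Aj}
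\|A_0\|_p\le CRT^{1/2},\qquad\|A_j\|_p\le CR_je^{-R_j/8}T^{1/2}+2T^{1/3}\quad(j\ge1).
\end{equation}

Let $\mathsf{E}$ be the event that $A_j\le T^{1/2+\varepsilon}$ for all $j$, and that
\begin{equation}\label{eq:good}
[K(v_j+r\e)]_\Gamma\le T^{2\varepsilon},\qquad\big[|\varphi(v_j+r'\e)-\varphi(v_j+r\e)-(r'-r)\gamma|\big]_\Gamma\le T^{2\varepsilon}|r-r'|^{1/2}
\end{equation}
for all $-1\le j\le J$, all integers $|r|,|r'|\le T$, and all integers $\Gamma\in[R,T^\varepsilon]$. There are at most $T^3$ conditions. By Lemma \ref{lem:phi}, translation invariance, \eqref{eq:Aj} and Markov's inequality, $\P(\mathsf{E}^\complement)$ decays faster than any power of $T$.

\subsection{Contraction on small circles}

The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:osc}
Let $F\ge0$ be continuous and subharmonic near $\{|z|\le e^{-\Gamma}\}$, and let $L\ge1$. Then $F\le3[F]_\Gamma$ on $\{|z|\le e^{-\Gamma-1}\}$, and
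\[
\big[|F-[F]_{\Gamma+L}|\big]_{\Gamma+L}\le CL^{-1}[F]_\Gamma.
\]
\end{lem}

In the next two lemmas we work on $\mathsf{E}$ and fix $0\le j\le J$. We take $v=v_j+r\e$ and $v'=v_{j-1}+r'\e$, and write $\delta=\varphi(v')-\varphi(v)$.

\begin{lem}[One step]\label{lem:step}
There is $C_1=C_1(\rho,\tau)\ge1$ with the following property. Suppose that $|r|,|r'|\le T/2$, that $\Gamma\in[2R_j,T^\varepsilon/2]$ is an integer, and that $[W(v,v')]_\Gamma\le A$ for some $A\in[T^{1/8},T^{2/3}]$. Then there is an integer $y$ with
\[
|y|\le C_1A\Gamma,\qquad[W(v+y\e,v')]_{2\Gamma}\le C_1A/\Gamma.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:osc}, $W(v,v')\le3A$ at all levels at least $\Gamma+1$. By \eqref{eq:Wphi}, at these levels
\begin{equation}\label{eq:deltabd}
|\delta|\le3A+K(v)+K(v').
\end{equation}
Lemma \ref{lem:osc} would already show that $|\delta|$ is nearly constant on a smaller circle. To control the sign of $\delta$ as well, we first add a long piece of the row.

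Let $k=\lceil6A\Gamma/\rho^2\rceil$. By \eqref{eq:gsize}, $3A\le k\gamma\le CA$ at all levels in $[\Gamma,2\Gamma]$. So, on the circles of levels $\Gamma+1$ and $2\Gamma$, we have $\delta+k\gamma\ge-K(v)-K(v')$. Let $F=W(v-k\e,v')$. By \eqref{eq:Wphi} and \eqref{eq:good}, on both circles
\begin{equation}\label{eq:Fdelta}
\big[|F-\delta-k\gamma|\big]\le CT^{2\varepsilon}(A\Gamma)^{1/2}\le A/\Gamma.
\end{equation}
The last inequality holds because $A^{1/2}\ge T^{1/16}$ and $\Gamma\le T^\varepsilon$.

In particular $[F]_{\Gamma+1}\le CA$. Lemma \ref{lem:osc} with $L=\Gamma-1$ now gives $[|F-[F]_{2\Gamma}|]_{2\Gamma}\le CA/\Gamma$. Also, $k|\gamma-[\gamma]_{2\Gamma}|\le CA/\Gamma$ at level $2\Gamma$, by \eqref{eq:gsize}. Together with \eqref{eq:Fdelta}, these bounds yield
\[
\big[|\delta-[\delta]_{2\Gamma}|\big]_{2\Gamma}\le CA/\Gamma.
\]
Take $y=\lfloor[\delta]_{2\Gamma}/[\gamma]_{2\Gamma}\rfloor$. Then $|y|\le CA\Gamma$ by \eqref{eq:deltabd}, and $[|\delta-y\gamma|]_{2\Gamma}\le CA/\Gamma$. Finally, \eqref{eq:Wphi} and \eqref{eq:good} give
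\[
[W(v+y\e,v')]_{2\Gamma}\le[|\delta-y\gamma|]_{2\Gamma}+CT^{2\varepsilon}(A\Gamma)^{1/2}\le CA/\Gamma.\qedhere
\]
\end{proof}

From now on we take $R_*=\max(\Gamma_*,2C_1)$.

\begin{lem}[Iteration]\label{lem:iter}
Let $\Gamma=2R_j$. Suppose that $|r|,|r'|\le T/4$ and that $[W(v,v')]_\Gamma\le A$ for some $A\in[T^{1/3},T^{2/3}]$. Then there is an integer $y$ with
\[
|H(v')-H(v+y\e)|\le T^{1/8},\qquad|y|\le CA\Gamma,\qquad\bigg|y-\frac{[\delta]_{8\Gamma}}{[\gamma]_{8\Gamma}}\bigg|\le\frac{CA}{\Gamma^2}.
\]
\end{lem}

\begin{proof}
Set $\Gamma_k=2^k\Gamma$, $\alpha_0=A$ and $\alpha_{k+1}=C_1\alpha_k/\Gamma_k$. Since $\Gamma\ge4C_1$, we have
\[
\alpha_{k+1}\le2^{-k}\alpha_k,\qquad\alpha_{k+1}\Gamma_{k+1}\le\tfrac12\alpha_k\Gamma_k.
\]
Let $k_*$ be the first index with $\alpha_{k_*}<T^{1/8}$. Since $\Gamma\le16\log T$, we have $3<k_*\le C(\log T)^{1/2}$, and hence $\Gamma_{k_*}\le T^\varepsilon/2$.

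We can therefore apply Lemma \ref{lem:step} $k_*$ times. This gives integers $y^{(0)}=0,y^{(1)},\dots,y^{(k_*)}$ with
\[
|y^{(k+1)}-y^{(k)}|\le C_1\alpha_k\Gamma_k,\qquad[W(v+y^{(k)}\e,v')]_{\Gamma_k}\le\alpha_k.
\]
All of them are at most $2C_1A\Gamma\le T/4$ in absolute value. Take $y=y^{(k_*)}$. The first claim follows from \eqref{eq:HW}, and the second has just been shown.

For the third, note that $\alpha_3\le CA\Gamma^{-3}$, so $|y-y^{(3)}|\le CA\Gamma^{-2}$. By \eqref{eq:Wphi} and \eqref{eq:good},
\[
\big|[\delta]_{8\Gamma}-y^{(3)}[\gamma]_{8\Gamma}\big|\le\alpha_3+CT^{2\varepsilon}(A\Gamma)^{1/2}\le CA\Gamma^{-3}.
\]
Dividing by $[\gamma]_{8\Gamma}$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}

We work on $\mathsf{E}$ and construct integers $x_{-1}=x,x_0,\dots,x_J$ of absolute value at most $T^{1/2+2\varepsilon}$. Suppose that $x_{j-1}$ has been constructed. By \eqref{eq:Wphi} and \eqref{eq:good},
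\[
[W(v_j+x_{j-1}\e,v_{j-1}+x_{j-1}\e)]_{2R_j}\le\big[|\varphi(v_{j-1})-\varphi(v_j)|\big]_{2R_j}+4T^{1/4+3\varepsilon}\le A_j.
\]
Apply Lemma \ref{lem:iter} with $A=A_j$. Call the resulting integer $y_j$, and set $x_j=x_{j-1}+y_j$. Since $|y_i|\le CA_iR_i\le CT^{1/2+\varepsilon}\log T$ for each $i\le j$, the bound on $x_j$ holds. Moreover,
\[
|H(v_{j-1}+x_{j-1}\e)-H(v_j+x_j\e)|\le T^{1/8}.
\]
Set $y=x_J-x$, and sum over $j$. Since $v_{-1}=n\dd$ and $v_J=0$, on $\mathsf{E}$ we obtain
\[
|h(x,n)-h(x+y,0)|\le\rho^{-1}(J+1)T^{1/8}\le T^{1/7}.
\]
Off $\mathsf{E}$, we set $y=\lfloor Y_n^{16R}\rfloor$.

It remains to compare $y$ with $Y_n^{16R}$ on $\mathsf{E}$. Use the last bound of Lemma \ref{lem:iter} for $j=0$, and use \eqref{eq:good} to move the base point from $x$ to $0$. This gives
\[
|y-Y_n^{16R}|\le CR^{-2}A_0+CR\,\big|[\varphi(v_0)]_{16R}\big|+CRT^{1/3}+C\sum_{j=1}^JR_jA_j.
\]
Since $[\gamma_+-\gamma_-]_{16R}=0$, the bound \eqref{eq:drift} gives $\|[\varphi(v_0)]_{16R}\|_p\le CRe^{-R/4}T^{1/2}+CNR$. With \eqref{eq:Aj}, it follows for large $T$ that
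\[
\|y-Y_n^{16R}\|_p\le CT^{1/2}\Big(R^{-1}+\sum_{j\ge0}R_j^2e^{-R_j/8}\Big)+CT^{1/3}(\log T)^2\le CR^{-1}T^{1/2}.
\]
This proves the theorem. \qed

\section{Gaussian limit for the displacement}\label{sec:clt}

In this section we prove Proposition \ref{prop:clt}. From here on, only the directions $a_\pm$ are needed.

\subsection{Fourier representation of the dynamics}

Let $\mathcal{F}_x$ be generated by the initial spins in the cells $x'\le x$, and let $\mathcal{H}=L^2(\mathcal{F}_0)\ominus L^2(\mathcal{F}_{-1})$. Let $\Theta$ and $U$ be the commuting unitary operators on $L^2$ given by the shift by one cell to the right and by one time step. Each centered $f\in L^2$ has an orthogonal expansion $f=\sum_x\Theta^xf_x$ with $f_x\in\mathcal{H}$. Define $\hat f(k)=\sum_xe^{\ii kx}f_x$, so that $\|f\|_2^2=\frac1{2\pi}\int_{-\pi}^\pi\|\hat f(k)\|^2dk$.

In one time step, forward or backward, a cell interacts only with its two neighbors. So $U\mathcal{H}$ is contained in $L^2(\mathcal{F}_1)$ and orthogonal to $L^2(\mathcal{F}_{-2})$. Hence there are contractions $U_-,U_0,U_+$ on $\mathcal{H}$ with
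\[
\widehat{Uf}(k)=U(k)\hat f(k),\qquad U(k)=e^{-\ii k}U_-+U_0+e^{\ii k}U_+.
\]
The operator $U(k)$ is unitary for almost every $k$, and so by continuity for all $k$.

Let $P$ be the orthogonal projection onto $\mathcal{Q}=\ker(U(0)-I)$. Put $U'=U_+-U_-$, and let $\A=PU'P$, regarded as an operator on $\mathcal{Q}$. Differentiating $U(k)^*U(k)=I$ at $k=0$ shows that $U(0)^*U'$ is self-adjoint. Since $PU(0)^*=P$, the bounded operator $\A$ is self-adjoint. It preserves real functions.

\begin{lem}\label{lem:avg}
For $q\in\mathcal{Q}$, $\kappa\in\R$ and $t\ge0$, we have $U(\kappa/T)^{\lfloor tT\rfloor}q\to e^{\ii\kappa t\A}q$ as $T\to\infty$.
\end{lem}

\begin{proof}
Let $n=\lfloor tT\rfloor$ and $q_l=e^{\ii\kappa l\A/T}q$. Since $U(\kappa/T)=U(0)+\ii\kappa T^{-1}U'+O(T^{-2})$, telescoping gives
\[
U(\kappa/T)^nq-q_n=\frac{\ii\kappa}T\sum_{l<n}U(\kappa/T)^{n-1-l}(I-P)U'q_l+O(T^{-1}).
\]
Split the sum into blocks of a fixed length $b$. Within a block, $q_l$ is constant and $U(\kappa/T)^i=U(0)^i$ for $i\le b$, up to errors $O(b/T)$. So the upper limit of the norm of the right side is at most
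\[
|\kappa|t\sup_{|s|\le|\kappa|t}\Big\|\frac1b\sum_{i<b}U(0)^i(I-P)U'e^{\ii s\A}q\Big\|.
\]
This tends to zero as $b\to\infty$, by the mean ergodic theorem and the compactness of the set $\{e^{\ii s\A}q:|s|\le|\kappa|t\}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:clt}}

Let $q_\Gamma=[\varphi(\e)-\gamma]_\Gamma/[\gamma]_\Gamma$. By Lemma \ref{lem:phi}(1), $q_\Gamma\in\mathcal{H}$. Computing $\varphi(n\dd+\e)$ along two paths gives the conservation law
\[
(U^n-I)q_\Gamma=(\Theta-I)Y_n^\Gamma,\qquad\text{that is,}\qquad\widehat{Y_n^\Gamma}(k)=\frac{U(k)^n-I}{e^{\ii k}-1}\,q_\Gamma.
\]
For $n=1$, the right side must be square integrable near $k=0$, so $q_\Gamma\in\mathcal{Q}$. We claim that the proposition holds with
\begin{equation}\label{eq:DG}
D_\Gamma=\tfrac12\langle q_\Gamma,|\A|q_\Gamma\rangle.
\end{equation}

Let $n=\lfloor tT\rfloor$. By Lemma \ref{lem:avg},
\[
T^{-1}\widehat{Y^\Gamma_n}(\kappa/T)\longrightarrow\frac{e^{\ii\kappa t\A}-I}{\ii\kappa}\,q_\Gamma.
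\]
For $|\kappa|\le\pi T$, the left side has norm at most $C\min(t,|\kappa|^{-1})\|q_\Gamma\|$, so the convergence also holds in $L^2(d\kappa)$. The limit is the Fourier transform of the $\mathcal{H}$-valued function
\[
g_t(y)=\big(\mathbf{1}\{0<y<t\A\}-\mathbf{1}\{t\A<y<0\}\big)q_\Gamma.
\]
By the spectral theorem, $\int\langle g_s(y),g_t(y)\rangle dy=2D_\Gamma\min(s,t)$. By Plancherel's theorem, any compactly supported step function $g:\R\to\mathcal{H}$ satisfies
\begin{equation}\label{eq:linear}
\limsup_{T\to\infty}\,T^{-1/2}\Big\|Y_n^\Gamma-\sum_x\Theta^xg(x/T)\Big\|_2\le\|g_t-g\|_{L^2(\R;\mathcal{H})}.
\end{equation}

We can make the right side arbitrarily small with a function $g$ that vanishes near $0$ and whose values are real and depend on finitely many cells. Indeed, such values are dense among the real elements of $\mathcal{H}$, because conditioning on the cells in $[-b,0]$ preserves $\mathcal{H}$. For finitely many such $g$, the sums $T^{-1/2}\sum_x\Theta^xg(x/T)$ converge jointly to centered Gaussians with covariances $\int\langle g,g'\rangle$. This is the central limit theorem for finitely dependent sequences.

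For large $T$, these sums are independent of the cells with $|x|\le T^{3/4}$. Those cells determine $B_T$ on any given compact set. Together with Donsker's theorem and \eqref{eq:linear}, this proves the proposition. \qed

\section{Positivity of the diffusion constant}\label{sec:pos}

In this section we prove Proposition \ref{prop:pos}.

\subsection{A local conservation law}

Evaluate the Lax matrices on the lattice $\Z\e_++\Z\e_-$ at $z=a_+$. Those in direction $\e_+$ then have rank one, and those in direction $\e_-$ are invertible. Let $\ell(v)$ be the range of the matrix on the edge $(v-\e_+,v)$. By flatness, the matrix $L$ on any edge $(v,v+\e_\pm)$ maps $\ell(v)$ into $\ell(v+\e_\pm)$. Hence the quantities $\log\|L\ell(v)\|$ are the increments of a function $\chi$ on the lattice, with $\chi(0)=0$. They lie in $L^2$ by Lemma \ref{lem:two}.

Let $q$ and $j$ be $\chi(\e)$ and $\chi(\dd)$ minus their means. Both depend only on the cells $-1$ and $0$, and $(U-I)q=(\Theta-I)j$. Thus $\hat q$ and $\hat j$ are trigonometric polynomials with $(U(k)-I)\hat q(k)=(e^{\ii k}-1)\hat j(k)$. Setting $k=0$ shows that $\hat q(0)\in\mathcal{Q}$. Differentiating at $k=0$ and applying $P$ gives
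\begin{equation}\label{eq:Aq}
\A\hat q(0)=P\hat j(0).
\end{equation}
Let $M=H(\e)-H(-\e)$, the sum of the values $m$ at the sites $-2,-1,0,1$.

\begin{lem}\label{lem:overlap}
We have $\E[jM^2]>0$.
\end{lem}

\begin{proof}
Compute $\chi(\dd)$ along the path $0\to-\e_-\to\dd$. Let $\tilde S_{-1}=S_{-1}(\frac12)$, and let $\ell$ be the range of $L_{a_+}(S_{-2};a_+)$. Then
\[
\chi(\dd)=\log\|L_{a_+}(\tilde S_{-1};a_+)\ell\|-\log\|L_{a_-}(S_{-1};a_+)\ell\|.
\]
Each term is a function of two independent uniform spins. In each case, $M$ is the sum of their two values $m$ and an independent centered variable; for the first term this uses that the gate conserves magnetization.

Apply Lemma \ref{lem:two} to each pair. The variable $s$ has density proportional to $s$ on $[0,4\rho]$. Given $s$, the square of the sum of the two values $m$ has mean $s^2/12$. The angles $\vartheta$ are $0$ and $2\tau$, respectively. Therefore
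\[
\E[jM^2]=\frac1{24}\Cov\Big(s^2,\ \log\frac{\cosh s-1}{\cosh s-\cos2\tau}\Big).
\]
Since $\cos2\tau<1$, both entries are strictly increasing in $s$, so the covariance is positive.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pos}}

The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:psi}
There is a deterministic function $c(z)$ such that, as $\Gamma\to\infty$,
\[
\int\Phi_z\big(\T(-\e,\e;z)u\big)\,\nu_z(du)=c(z)+\frac{2M^2}\Gamma+o(\Gamma^{-1}),
\]
uniformly in the spins and in $\arg z$.
\end{lem}

Since $q_\Gamma\in\mathcal{Q}$ and $j$ depends only on the cells $-1$ and $0$, the identity \eqref{eq:Aq} gives
\[
\langle q_\Gamma,\A\hat q(0)\rangle=\langle q_\Gamma,\hat j(0)\rangle=\E\big[j\,(\Theta^{-1}q_\Gamma+q_\Gamma)\big]=\frac{\E\big[j\,[\varphi(\e)-\varphi(-\e)]_\Gamma\big]}{[\gamma]_\Gamma}.
\]
Now $\varphi(\e)-\varphi(-\e)=\Phi_z(\T(-\e,\e)u_{-\e})-\Phi_z(u_{-\e})$. The line $u_{-\e}$ has law $\nu_z$ and is independent of the cells $-1$ and $0$. Since $j$ is centered, Lemmas \ref{lem:psi} and \ref{lem:overlap} and \eqref{eq:gsize} yield
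\[
\lim_{\Gamma\to\infty}\langle q_\Gamma,\A\hat q(0)\rangle=\frac3{2\rho^2}\,\E[jM^2]>0.
\]
By the spectral theorem and the Cauchy--Schwarz inequality,
\[
|\langle q_\Gamma,\A\hat q(0)\rangle|^2\le2D_\Gamma\,\langle\hat q(0),|\A|\hat q(0)\rangle.
\]
The last factor is finite and does not depend on $\Gamma$. This proves the proposition. \qed

\appendix

\section{Proofs of two analytic estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:osc}]
By scaling, we may take $\Gamma=0$. The Poisson--Jensen formula \cite{Ran} gives
\[
F(z)=F_0(z)-\int_{|w|<1}g(z,w)\,\mu(dw),\qquad g(z,w)=\log\Big|\frac{1-\bar wz}{z-w}\Big|\ge0.
\]
Here $\mu\ge0$, and $F_0\ge0$ is harmonic with $F_0(0)=[F]_0$. Harnack's inequality gives the first claim. It also gives $|F_0-F_0(0)|\le Ce^{-L}[F]_0$ on the circle $|z|=e^{-L}$.

Write $|w|=e^{-l}$. Evaluating the formula at $z=0$ shows that $\int l\,d\mu\le[F]_0$. On the circle $|z|=e^{-L}$, with $\vartheta=\arg(z/w)$,
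\[
g(z,w)-[g(\cdot,w)]_L=\sum_{k\ge1}\frac{e^{-k|L-l|}-e^{-k(L+l)}}k\cos k\vartheta.
\]
If $l\le L/2$, the $k$-th coefficient is at most $2le^{-kL/2}$. If $l>L/2$, it is at most $1/k$. In both cases, the $L^2$ norm of the series is at most $Cl/L$. Integrating against $\mu$ proves the second claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:psi}]
Let $G=\T(-\e,\e;z)$. Uniformly in the spins,
\[
G_{11}=e^M+O(|z|),\qquad G_{22}=e^{-M}+O(|z|),\qquad G_{12}=O(1),\qquad G_{21}=O(|z|).
\]
Let $u,w\sim\nu_z$ be independent, with slopes $r,r'$. Below, $\E$ is taken over $u,w$ only. By \eqref{eq:nu}, the arguments of $r,r'$ are uniform and independent of $\xi=\log|r|$ and $\xi'=\log|r'|$. The latter have density
\begin{equation}\label{eq:xi}
\frac{1-e^{-2\Gamma}}{\Gamma\,(1+e^{2\xi})(1+e^{-2\xi-2\Gamma})}.
\end{equation}
Up to a term that does not depend on $G$, the integral in the lemma equals $\E\log|G_{21}+G_{22}r-r'(G_{11}+G_{12}r)|$. Averaging over the argument of $r'$ turns this into
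\[
\E\max(\xi-M+\delta_1,\ \xi'+M+\delta_2),\qquad\delta_1=\log\big|e^M(G_{22}+G_{21}/r)\big|,\quad\delta_2=\log\big|e^{-M}(G_{11}+G_{12}r)\big|.
\]

We claim that deleting $\delta_1,\delta_2$ changes this expectation by $o(\Gamma^{-1})$. Let $\Lambda=\Gamma^{1/4}$. Call $\xi$ \emph{central} if $\xi\in[\Lambda-\Gamma,-\Lambda]$, and call $\xi'$ central if $\xi'\in[2\Lambda-\Gamma,-2\Lambda]$. There are four cases.
\begin{itemize}
\item If $\xi$ is central, then $\delta_1,\delta_2=O(e^{-\Lambda})$.
\item If $\xi'$ is central and $\xi>-\Lambda$, then $\delta_1=O(e^{-\Lambda})$. The second entry is at most $\xi-\Lambda+C$, with or without $\delta_2$, so it does not affect the maximum.
\item If $\xi'$ is central and $\xi<\Lambda-\Gamma$, then $\delta_2=O(e^{-\Lambda})$. The first entry is at most $\xi'-\Lambda+C$, with or without $\delta_1$, so it does not affect the maximum.
\item Suppose that neither is central. The average of $|\delta_1|+|\delta_2|$ over the argument of $r$ is at most $C+\xi^++(-\Gamma-\xi)^+$. By \eqref{eq:xi} and independence, this case contributes $O(\Lambda^2/\Gamma^2)$.
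\end{itemize}
This proves the claim. Since $\xi-\xi'$ is symmetric,
\[
\E\max(\xi-M,\xi'+M)=\E\max(\xi,\xi')+\frac12\int_0^{2|M|}\P(|\xi-\xi'|\le y)\,dy.
\]
By \eqref{eq:xi}, the density of $\xi-\xi'$ is $(1+o(1))/\Gamma$, uniformly on bounded sets. So the last term is $2M^2/\Gamma+o(\Gamma^{-1})$.
\end{proof}

\end{document}
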